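\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{SATZ}{Theorem}[subsection]
\newtheorem{LEMMA}[SATZ]{Lemma}
\newtheorem{PROP}[SATZ]{Proposition}
\newtheorem{KOR}[SATZ]{Corollary}
\theoremstyle{definition}
\newtheorem{BEM}[SATZ]{Remark}
\newtheorem{PAR}[SATZ]{}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\oM}{\overline{M}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Or}{O}
\DeclareMathOperator{\Sym}{Sym}
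\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Lie}{Lie}

\title{Stable coherent cohomology of Siegel modular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Abstract}

We determine the cohomology, in a fixed degree, of the automorphic vector bundle of a fixed weight on toroidal compactifications of Siegel modular varieties of large genus and arbitrary level. The stable range is explicit and linear. As in the Borel--Weil--Bott theorem, at most one degree survives. The cohomology in that degree is a space of holomorphic theta series of another weight. As a consequence, the functor underlying Hirzebruch--Mumford proportionality is bijective on $\Ext$-groups between tensor bundles in a stable range.

\tableofcontents

\section{Introduction}

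Let $\Gamma\subset\Sp_{2g}(\Z)$ be a congruence subgroup, $M=\Gamma\backslash\mathbb{H}_g$ the Siegel modular variety, and $\oM$ a smooth projective toroidal compactification. We regard these as stacks when $\Gamma$ has torsion. The compact dual $M^\vee$ is the Lagrangian Grassmannian. An equivariant vector bundle $\cE$ on $M^\vee$ gives an {\bf automorphic vector bundle} on $M$, whose canonical extension to $\oM$ we denote by $\Xi^*\cE$. The irreducible ones are the bundles $\cE_\lambda$ obtained from the Hodge bundle $E$ and a dominant weight $\lambda$ of $\GL_g$. The sections of $\cE_\lambda$ form the space $M_\lambda(\Gamma)$ of Siegel modular forms of weight $\lambda$. We put $\omega=\det E$.

Hirzebruch \cite{Hir} and Mumford \cite{Mum} showed that $\cE$ and $\Xi^*\cE$ have proportional Chern numbers. H\"ormann \cite{Hor} derived this from the effect of $\Xi^*$ on a single $\Ext$-group of top degree. Chern numbers, however, do not determine the individual groups $H^i(\oM,\cE_\lambda)$. On $M^\vee$ these are given by Bott's theorem. On $\oM$ there are vanishing theorems for sufficiently regular weights (see e.g.\ \cite{Lan2}), and the weights with regular infinitesimal character are related to the cohomology of local systems \cite[Ch.~VI]{FC}. For the other weights no such topological interpretation is available.

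Two classical results suggest that there is a simple answer for large $g$. Borel \cite{Bor} computed the stable cohomology of the local systems. Freitag \cite{Fre77,Fre80} showed that the stable holomorphic modular forms are theta series. In this article we compute the stable coherent cohomology in every weight and every degree.

For $k\in\Z$ and partitions $\alpha,\beta$ consider the weight
\[ \lambda=k+[\alpha;\beta]:=(k+\alpha_1,k+\alpha_2,\dots,k,\dots,k,\dots,k-\beta_2,k-\beta_1), \]
written $k+\alpha$ if $\beta=\emptyset$. We call the pair $(\lambda,i)$ {\bf stable} if
\begin{equation}\label{stable}
 g\ \ge\ 2\max(k,0)+4\,(|\alpha|+|\beta|+i)+6 .
\end{equation}
The dependence on $k$ matches the bound $g>2k$ for singular modular forms. We do not claim that the other constants are optimal.

The answer involves the {\bf modification rule} for $\Or(2k)$, $k\ge0$. A partition $\tau$, with transpose $\tau'$, is {\bf admissible} if $\tau_1'+\tau_2'\le 2k$. Such partitions index the irreducible representations $S_{[\tau]}$ of $\Or(2k)$. To any partition $\alpha$ attach the sequence
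\[ x_j=\alpha'_j-k-j+1\qquad(j\ge1). \]
If $x_a+x_b=0$ for some $a<b$, put $i_k(\alpha)=\infty$. Otherwise a permutation and an even number of sign changes turn $x$ into the sequence of a unique admissible partition $\tau_k(\alpha)$, and we put
\[ i_k(\alpha)=\#\{a<b\mid x_a+x_b>0\}. \]

\medskip
{\bf Theorem \ref{MAIN}.} {\em Let $\lambda=k+[\alpha;\beta]$ and let $(\lambda,i)$ be stable. Then
\[ H^i(\oM,\cE_\lambda)\cong
\begin{cases} M_{k+\tau_k(\alpha)}(\Gamma)&\text{if $k\ge0$, $\beta=\emptyset$ and $i=i_k(\alpha)$,}\\
0&\text{otherwise,}\end{cases} \]
compatibly with the Hecke operators of $\Sp_{2g}$. For $\Gamma=\Sp_{2g}(\Z)$ the space in the first line is
\[ \bigoplus_L S_{[\tau_k(\alpha)]}(L\otimes\C)^{\Or(L)}, \]
where $L$ runs over the classes of positive definite even unimodular lattices of rank $2k$.}

\medskip
{\bf Example 1.} For line bundles we obtain, at every level,
\[ H^i(\oM,\omega^k)=0\qquad\text{for }k\ge0\text{ and }0<i\le (g-2k-6)/4 . \]

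\medskip
{\bf Example 2.} For $k=0$ the only admissible partition is $\emptyset$, and all stable classes come from the compact dual (Corollary~\ref{EXT}). For $\alpha=(2)$ we have $x=(1,0,-2,\dots)$ and $i_0(\alpha)=1$. The corresponding class is $c_1(\omega)\in H^1(\oM,\Sym^2E)$. For the weights with $k=0$ that occur in dual BGG complexes, the theorem agrees with Borel's.

\medskip
{\bf Example 3.} Take $\Gamma=\Sp_{2g}(\Z)$, $k=4$ and $\alpha=(2^9)$. Then $x=(5,4,-6,-7,\dots)$, so $i_4(\alpha)=1$ and $\tau_4(\alpha)=\emptyset$. Thus $H^1(\oM,S_{(2^9)}E\otimes\omega^4)$ is one-dimensional for $g\ge90$, with the Hecke eigenvalues of the theta series of $E_8$. Like every stable class with $k>0$, this class has singular infinitesimal character, so no local system detects it.

\medskip
The proof starts from Su's theorem \cite{Su} that automorphic forms compute coherent cohomology. We first remove the Eisenstein series with the help of Franke's filtration \cite{Fra}; for local systems the filtration was used in this way by Li and Sun \cite{LS}, among others. The main step is then Proposition~\ref{LOCAL}: a unitary representation of $\Sp_{2g}(\R)$ that contributes in the stable range is a theta lift from the {\em compact} group $\Or(2k)$. The Vogan--Zuckerman classification does not apply to singular infinitesimal characters. Instead we show that such a representation has slowly decaying matrix coefficients, which forces it to have low rank. This link between rank and decay goes back to Howe \cite{How82}. By Li's classification \cite{Li1} the representation is a theta lift from some $\Or(p,q)$, and a Casimir inequality on $\Or(p,q)$ gives $q=0$. The Lie algebra cohomology of the remaining representations is known from Enright \cite{Enr} and Sam--Snowden--Weyman \cite{SSW}, and this is where the modification rule comes from. The principle that cohomology of low degree consists of theta lifts is familiar for local systems, see \cite{BMM}.

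\section*{Notation}

We work over $\C$. Let $G=\Sp_{2g}(\R)$, with maximal compact subgroup $K=\mathrm{U}(g)$ and complexified Lie algebra $\fg=\fp^-\oplus\fk\oplus\fp^+$, where $\fp^+\cong\Sym^2\C^g$. Put $\fq=\fk\oplus\fp^-$. The $K$-module of highest weight $\lambda$ is $V_\lambda$, and $\fp^-$ acts on it by zero. Parabolic induction is normalized. For $\lambda=k+[\alpha;\beta]$ we always write $s=|\alpha|+|\beta|$ and $\lambda^\circ_j=\lambda_j-k$.

\section{Automorphic forms}

\subsection{Coherent cohomology and Lie algebra cohomology}

\begin{PAR}
For a $(\fg,K)$-module $\pi$ put
\[ H^i_\lambda(\pi):=H^i(\fq,K;\pi\otimes V_\lambda^*)=\Hom_K(V_\lambda,H^i(\fp^-,\pi)). \]
This is the cohomology of the complex $\Hom_K(\Lambda^\bullet\fp^-\otimes V_\lambda,\pi)$.
\end{PAR}

\begin{PAR}\label{SU}
Let $\cA$ be the space of automorphic forms on $\Gamma\backslash G$. The main theorem of \cite{Su}, restricted to a connected component, gives Hecke equivariant isomorphisms
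\begin{equation}\label{su} H^i(\oM,\cE_\lambda)\cong H^i_\lambda(\cA). \end{equation}
More generally, $H^i(\fq,K;\cA\otimes V)$ computes the cohomology of the automorphic bundle attached to any finite dimensional $(\fq,K)$-module $V$. The isomorphism comes from a Dolbeault resolution which is functorial and exact in $V$. The theorem is stated for neat level; the general case follows by taking invariants under a finite group.

Let $\cA^2\subset\cA$ be the subspace of square integrable forms. It is a direct sum of irreducible unitary $(\fg,K)$-modules.
\end{PAR}

\subsection{Eisenstein series}

For $1\le n\le g$ let $P_n\subset G$ be the standard parabolic with Levi factor $\GL_n(\R)\times\Sp_{2g-2n}(\R)$. Let $H_n$ be the identity matrix in $\mathfrak{gl}_n(\R)$. The eigenvalues of $\operatorname{ad}H_n$ on $\Lie P_n$ lie in $\{0,1,2\}$, and half their sum is $n(2g-n+1)/2$.

\begin{LEMMA}\label{INDUCED}
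Let $(\lambda,i)$ be stable. Let $\sigma$ be a representation of the Levi factor of $P_n$ on which $H_n$ acts locally finitely, with eigenvalues of non-negative real part. Then $H^j_\lambda(\Ind_{P_n}^G\sigma)=0$ for all $j\le i$.
\end{LEMMA}

\begin{proof}
Put $K_P=K\cap P_n$ and $\fr=\fq\cap(\Lie P_n)_\C$. Since $G=P_nK$ we have $\fq=\fk+\fr$, hence $\fr/\fk_P\cong\fq/\fk$. Restriction to $\fr$ and evaluation at $1\in G$ define a map from the complex computing $H^\bullet_\lambda(\Ind\sigma)$ to the $(\fr,K_P)$-complex
\[ C^\bullet=\Hom_{K_P}\bigl(\Lambda^\bullet(\fr/\fk_P)\otimes V_\lambda,\ \sigma\otimes\delta^{1/2}\bigr), \]
where $\delta$ is the modulus character. It is bijective by Frobenius reciprocity.

Write $H_n=X^++X^-$ with $X^\pm\in\fp^\pm$, and put $W=[X^+,X^-]$. A computation in $\mathfrak{sl}_2$ gives $W=\operatorname{diag}(1_n,0)\in\fk=\mathfrak{gl}_g$ and $[W,X^\pm]=\pm2X^\pm$. The element $Y=W-X^++X^-$ satisfies $[H_n,Y]=2Y$, so it lies in the nilradical of $(\Lie P_n)_\C$. Therefore
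\[ Z:=H_n+Y=W+2X^- \]
belongs to $\fr$. The group $K_P$ fixes $H_n$, hence also $X^\pm$ and $Z$. So contraction with $Z$ preserves $C^\bullet$, and by Cartan's formula $Z$ acts by zero on cohomology.

On $\sigma\otimes\delta^{1/2}$ the element $Z$ acts as $H_n$. On $V_\lambda$ it acts as $W$, with eigenvalues at most $nk+|\alpha|$. On $\fr/\fk_P$ its eigenvalues lie in $\{0,1,2\}$. Thus $Z$ acts locally finitely on $C^j$, with eigenvalues of real part at least
\[ n\Bigl(\frac{2g-n+1}{2}-k\Bigr)-|\alpha|-2j\ \ge\ \frac{g+1}{2}-k-s-2i\ >\ 0 . \]
It is therefore invertible on $H^j(C^\bullet)$, and this group vanishes.
\end{proof}

\begin{PROP}\label{DISC}
If $(\lambda,i)$ is stable, the map $H^i_\lambda(\cA^2)\to H^i_\lambda(\cA)$ is bijective.
\end{PROP}

\begin{proof}
By \cite[Theorem 14]{Fra}, the automorphic forms with a given generalized infinitesimal character have a finite filtration of the following kind. Each graded piece is a direct sum of direct summands of modules
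\[ \Ind_P^G\bigl(\Pi\otimes e^\nu\otimes\Sym(\fa_{P,\C}^*)\bigr). \]
Here $P$ is a standard rational parabolic, $\Pi$ belongs to the unitary discrete spectrum of its Levi factor, $\operatorname{Re}\nu$ lies in the closed positive chamber, and $\fa_P$ acts locally nilpotently on the symmetric algebra. The terms with $P=G$ are the image of $\cA^2$.

Hence the induced filtrations on $\cA/\cA^2$ involve only proper parabolics. Such a $P$ lies in some $P_n$, and $\operatorname{Re}\nu(H_n)\ge0$. Induction in stages and Lemma~\ref{INDUCED} give $H^j_\lambda(\cA/\cA^2)=0$ for $j\le i$. Now use the long exact sequence.
\end{proof}

\section{Unitary representations}

\subsection{Theta lifts}

\begin{PAR}\label{THETA}
Let $p+q=2m<g$. As a $K$-module, the Fock model for the dual pair $(G,\Or(p,q))$ is
\[ \cF_{p,q}=\Sym(\C^g\otimes\C^p)\otimes\Sym((\C^g)^*\otimes\C^q)\otimes{\det}^{(p-q)/2}. \]
An irreducible module $\pi$ is the {\bf theta lift} of an irreducible module $\sigma$ of $\Or(p,q)$ if $\pi\otimes\sigma$ is a quotient of $\cF_{p,q}$. In that case:
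\begin{itemize}
\item[(K)] The highest weight of a $K$-type of $\pi$ has the form $\frac{p-q}{2}+[a;b]$, where $a$ has at most $p$ parts and $b$ has at most $q$ parts. This can be read off from $\cF_{p,q}$.
\item[(D)] If this $K$-type occurs in $\pi$, then $\sigma$ contains an $\Or(p)\times\Or(q)$-type of $(\C^p)^{\otimes d_1}\otimes(\C^q)^{\otimes d_2}$ with $d_1+d_2\le|a|+|b|$. This is Howe's correspondence between types of minimal degree \cite[\S\S3--4]{How89}.
\item[(I)] If $\chi_\sigma\in\C^m$ is the infinitesimal character of $\sigma$, then that of $\pi$ is $(\chi_\sigma,g-m,g-m-1,\dots,1)$, see \cite{Prz}.
\end{itemize}
\end{PAR}

\begin{PAR}\label{RANK}
Let $\pi$ be an irreducible unitary representation of $G$. Its restriction to the unipotent radical of $P_g$ has a spectral measure on the space of real quadratic forms in $g$ variables. By Howe \cite{How82} this measure is carried by the forms of a single rank $r$, the {\bf rank} of $\pi$. If $r<g$, then $r$ is even and $\pi$ is the theta lift of an irreducible {\em unitary} representation of some $\Or(p,q)$ with $p+q=r$. This is Li's classification \cite{Li1,Li2}.
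\end{PAR}

\begin{PAR}
For $0\le 2k<g$ we have, by \cite{KV},
\[ \cF_{2k,0}=\bigoplus_{\tau\text{ admissible}}L(k+\tau)\otimes S_{[\tau]}, \]
where $L(k+\tau)$ is the irreducible unitary lowest weight module with lowest $K$-type $V_{k+\tau}$.
\end{PAR}

\begin{LEMMA}[\cite{Enr,SSW}]\label{KOSZUL}
Let $0\le2k<g$ and $\lambda=k+[\alpha;\beta]$. The space $H^i_\lambda(L(k+\tau))$ is one-dimensional if $\beta=\emptyset$, $i=i_k(\alpha)$ and $\tau=\tau_k(\alpha)$. In this case $|\tau|\le|\alpha|$. Otherwise it is zero.
\end{LEMMA}

\begin{proof}
The algebra $A=\Sym(\fp^+)$ acts on $B=\Sym(\C^g\otimes\C^{2k})$ through multiplication by the $\Or(2k)$-invariant quadrics. By unitarity, the complex computing $H^\bullet(\fp^-,\cF_{2k,0})$ is adjoint, up to sign, to the Koszul complex computing $H_\bullet(\fp^+,\cF_{2k,0})$. Both are finite dimensional in each weight of the center of $K$. Hence
\[ H^i(\fp^-,\cF_{2k,0})\cong\Tor_i^A(B,\C)\otimes{\det}^k \]
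as $K\times\Or(2k)$-modules. The main theorem of \cite[\S4]{SSW} states that
\[ \Tor_i^A(B,\C)=\bigoplus_{i_k(\alpha)=i}V_\alpha\otimes S_{[\tau_k(\alpha)]}, \]
the sum being over partitions with at most $g$ parts. Take the $S_{[\tau]}$-isotypic part. The inequality holds because $S_{[\tau]}$ then occurs in degree $|\alpha|-2i$ of $B$.
\end{proof}

\subsection{Matrix coefficients}

\begin{PAR}\label{CM}
Let $\fa=\R^g$ be the diagonal split Cartan subalgebra, and $\fn$ the nilradical of the standard Borel subalgebra. Then $\rho=(g,\dots,1)$, and the closed positive chamber is $\fa^+=\{t_1\ge\dots\ge t_g\ge0\}$. For $\xi\in\R^g$ we say that a $(\fg,K)$-module of finite length has {\bf decay} $\xi$ if, for every $\varepsilon>0$, each of its $K$-finite matrix coefficients $\phi$ satisfies
\[ |\phi(\exp(-t))|\ll\exp\Bigl(-\sum_j(\xi_j-\varepsilon)t_j\Bigr)\qquad(t\in\fa^+). \]
The minimal weights of $\fa$ on $\pi/\fn\pi$ are leading exponents of matrix coefficients of $\pi$ (\cite[\S8]{CM}, \cite[\S6]{HS}). So if $\pi$ has decay $\xi$, every weight $w$ of $\pi/\fn\pi$ satisfies $\operatorname{Re}w\ge\xi$ on $\fa^+$. In particular $\operatorname{Re}w_1\ge\xi_1$.
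\end{PAR}

\begin{LEMMA}\label{FAST}
An irreducible unitary representation $\pi$ of rank $g$ has decay $\xi$, where $\xi_j=\frac{g+1}{2}-j$.
\end{LEMMA}

\begin{proof}
By Mackey's imprimitivity theorem, the restriction of $\pi$ to $\GL_g(\R)\subset P_g$ is a sum of representations induced from the groups $\Or(p,q)$ with $p+q=g$. Its restriction to $\SL_g(\R)$ is therefore a sum of representations induced from the groups $\SO(p,q)$.

The representation $L^2(\SL_g(\R)/\SO(p,q))$ is tempered. Indeed, by the criterion of \cite{BK} it suffices to compare, for each split element of $\mathfrak{so}(p,q)$, the sums of the absolute values of its eigenvalues on $\mathfrak{so}(p,q)=\Lambda^2\R^g$ and on $\mathfrak{sl}_g/\mathfrak{so}(p,q)=\Sym^2\R^g/\R$. The first sum is visibly at most the second, as required.

Let $v$ be an $\SO(g)$-finite unit vector in one of the induced representations. Let $v_1,\dots,v_{d(v)}$ be an orthonormal basis of the span of its $\SO(g)$-orbit. The pointwise norm of $v$ is bounded by $x\mapsto(\sum_a\|v_a(x)\|^2)^{1/2}$, an $\SO(g)$-invariant function of $L^2$-norm $d(v)^{1/2}$. Applying \cite{CHH} to these functions gives
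\[ |\langle\pi(h)v,w\rangle|\le d(v)^{1/2}d(w)^{1/2}\,\varphi_0(h)\qquad(h\in\SL_g(\R)), \]
where $\varphi_0$ is Harish-Chandra's spherical function for $\SL_g(\R)$. Translating $w$ by a positive scalar in $\GL_g(\R)$ changes neither its norm nor $d(w)$. The lemma now follows from the standard estimate for $\varphi_0$, since $\xi$ is the half sum of the positive roots of $\GL_g$.
\end{proof}

\begin{LEMMA}\label{SLOW}
Let $\pi'$ be an irreducible $(\fg,K)$-module containing the $K$-type $\det^k$, $k\ge0$. Suppose that its infinitesimal character $\chi'$ is real and that $c:=\max_j|\chi_j'|>k$. If $\pi'$ has decay $\xi$, then $\xi_1\le g-c$.
\end{LEMMA}

\begin{proof}
By the subrepresentation theorem, $\pi'$ embeds in a principal series $I(\nu)$, where $\nu$ is a signed permutation of $\chi'$. The inducing character on $\{\pm1\}^g$ must be $\det^k$, which is invariant under the Weyl group. The $K$-type $\det^k$ occurs exactly once in $I(\nu)$.

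If $a$ is a simple root with $\langle\nu,a\rangle>0$, the standard intertwining integral $I(\nu)\to I(s_a\nu)$ converges. Up to a non-zero constant, it acts on the type $\det^k$ by
\[ \int_\R(1+x^2)^{-(1+\nu_j-\nu_{j+1})/2}\,dx
\qquad\text{or}\qquad
\frac{2^{-\nu_g}\,\Gamma(\nu_g)}{\Gamma\bigl(\frac{\nu_g+1+k}{2}\bigr)\Gamma\bigl(\frac{\nu_g+1-k}{2}\bigr)}, \]
according as $a=e_j-e_{j+1}$ or $a=2e_g$. The first number is positive, and the second is non-zero for $\nu_g=c$. In these cases the operator is non-zero, hence injective, on $\pi'$.

If $\nu$ has an entry $c$, we use these operators to move such an entry to the last place and change its sign. So we may assume that $\nu$ has an entry $-c$, and we move such an entry to the first place. Thus $\pi'$ embeds in some $I(\nu)$ with $\nu_1=-c$. Evaluation at $1$ shows that $\nu+\rho$ is a weight of $\pi'/\fn\pi'$. Its first coordinate is $g-c$, and \ref{CM} applies.
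\end{proof}

\subsection{Representations with stable cohomology}

\begin{PROP}\label{LOCAL}
Let $(\lambda,i)$ be stable, $\lambda=k+[\alpha;\beta]$, and let $\pi$ be an irreducible unitary $(\fg,K)$-module with $H^i_\lambda(\pi)\ne0$. Then $k\ge0$ and $\pi\cong L(k+\tau)$ for an admissible partition $\tau$.
\end{PROP}

\begin{proof}
By the Casselman--Osborne lemma \cite{CO}, $\pi$ has infinitesimal character
\[ \chi=(\lambda_1-1,\dots,\lambda_g-g). \]
Moreover $\pi$ contains a $K$-type $V_\mu$ of $\Lambda^i\fp^-\otimes V_\lambda$. Thus $\mu=\lambda-\eta$ for a weight $\eta$ of $\Lambda^i\Sym^2\C^g$, and we have $0\le\eta_j\le i+1$ and $\sum_j\eta_j=2i$. With $\mu^\circ_j=\mu_j-k$ this gives
\begin{equation}\label{small}
 \sum_j|\mu_j^\circ|\le D:=s+2i,\qquad \max_j|\mu_j^\circ|\le f:=s+i+1 .
\end{equation}

STEP 1: $k\ge0$. Let $v\in V_\mu\subset\pi$ be a unit vector and $(X_a)$ an orthonormal basis of $\fp^+$. Expanding the Casimir operator shows that $\sum_a\|X_av\|^2$ is a positive multiple of
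\[ \Delta=\sum_j(\mu_j+g+1-j)^2-\sum_j(\lambda_j-j)^2 . \]
So $\Delta\ge0$; this is a case of Parthasarathy's inequality. On the other hand,
\begin{align*}
\Delta&=\sum_j(g+1-\eta_j)(2\lambda_j-\eta_j+g+1-2j)\\
&=2k\bigl(g(g+1)-2i\bigr)+2\sum_j(g+1-\eta_j)\lambda_j^\circ+\sum_j\eta_j(\eta_j+2j-2g-2)\\
&\le 2k\bigl(g(g+1)-2i\bigr)+2(g+1)s+2i(i-1).
\end{align*}
For $k\le-1$ this is at most $-2(g+1)(g-s)+2i(i+1)$, which is negative by (\ref{stable}). Hence $k\ge0$, and (\ref{stable}) can be written as
\begin{equation}\label{range}
 g\ \ge\ 2k+4f+2\ =\ 2k+2D+2s+6 .
\end{equation}

STEP 2: $\pi$ has rank less than $g$. Let $F$ be the irreducible finite dimensional representation of $G$ with extremal weight $-\mu^\circ$. A vector of this weight generates the $K$-type $V_{\mu^\circ}^*$. Since $V_\mu=\det^k\otimes V_{\mu^\circ}$, some irreducible subquotient $\pi'$ of $\pi\otimes F$ contains $\det^k$. By \cite{Kos} the infinitesimal character $\chi'$ of $\pi'$ is the sum of $\chi$ and a weight of $F$. By (\ref{small}) the coordinates of the weights of $F$ have absolute value at most $f$. As $|\chi_g|\ge g-k$, we get
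\[ c:=\max_j|\chi'_j|\ \ge\ g-k-f\ >\ k . \]

Suppose that $\pi$ has rank $g$. The matrix coefficients of $\pi'$ are sums of products of those of $\pi$ and of $F$. By Lemma~\ref{FAST}, $\pi'$ therefore has decay $\xi$ with $\xi_j=\frac{g+1}2-j-f$. Lemma~\ref{SLOW} gives
\[ \frac{g-1}{2}-f\ \le\ g-c\ \le\ k+f . \]
This says $g\le2k+4f+1$, contrary to (\ref{range}).

By \ref{RANK}, $\pi$ is thus the theta lift of an irreducible unitary representation $\sigma$ of $\Or(p,q)$, where $p+q=2m<g$.

STEP 3: $p-q=2k$. At least $g-D$ entries of $\mu$ are equal to $k$. If $2k>p-q$, then (K) gives $p\ge g-D$, hence $q<D$ and $2k>g-2D$. If $2k<p-q$, then (K) gives $q\ge g-D$, hence $p<D$ and $2k<2D-g$. Both conclusions contradict (\ref{range}). So $p=2k+q$ and $m=k+q$.

STEP 4: $q=0$. Normalize the Casimir operator of $\Or(p,q)$ so that it acts on $\sigma$ by $\Omega=\sum_j\chi_{\sigma,j}^2-\sum_{j=0}^{m-1}j^2$. By (I),
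\[ \Omega=\sum_{j=1}^g(\lambda_j-j)^2-\sum_{j=1}^g(m-j)^2
 =gq\,(g+1-p)+\sum_j\lambda_j^\circ(\lambda_j^\circ+2k-2j). \]
In the last sum the terms with $\lambda_j^\circ<0$ are positive, since there $j>g-s>k$. The terms with $\lambda_j^\circ>0$ have $j\le s$, and together they contribute at least $-2s^2$.

Since $\sigma$ is unitary, $\Omega$ is at most the eigenvalue of the Casimir operator of $\Or(p)\times\Or(q)$ on any of its types. On a constituent of $(\C^n)^{\otimes d}$ of highest weight $w$, the Casimir operator of $\Or(n)$ acts by $\sum_jw_j(w_j+n-2j)\le d(d+n)$. So (D), (\ref{small}) and Step~3 give $\Omega\le D(D+p)$. Altogether
\begin{equation}\label{casimir}
 gq\,(g+1-p)\ \le\ D(D+2k+q)+2s^2 .
\end{equation}

Suppose that $q\ge1$. From $p=m+k<g/2+k$ and (\ref{range}) we obtain
\[ g+1-p>D+s,\qquad gq\ge g+q-1>2k+q+2D+2s . \]
The product of these two inequalities contradicts (\ref{casimir}). Hence $(p,q)=(2k,0)$, and $\pi$ is one of the modules $L(k+\tau)$.
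\end{proof}

\section{Stable cohomology}

\subsection{The main theorem}

\begin{SATZ}\label{MAIN}
Let $\lambda=k+[\alpha;\beta]$ and let $(\lambda,i)$ be stable. Then $H^i(\oM,\cE_\lambda)$ vanishes unless $k\ge0$, $\beta=\emptyset$ and $i=i_k(\alpha)$. In that case, with $\tau=\tau_k(\alpha)$, there is an isomorphism
\[ H^i(\oM,\cE_\lambda)\cong M_{k+\tau}(\Gamma) \]
compatible with the Hecke operators of $\Sp_{2g}$. For $\Gamma=\Sp_{2g}(\Z)$ this space is $\bigoplus_LS_{[\tau]}(L\otimes\C)^{\Or(L)}$, where $L$ runs over the classes of positive definite even unimodular lattices of rank $2k$.
\end{SATZ}

\begin{proof}
By (\ref{su}) and Proposition~\ref{DISC},
\[ H^i(\oM,\cE_\lambda)\cong\bigoplus_\pi\Hom_{\fg,K}(\pi,\cA^2)\otimes H^i_\lambda(\pi), \]
where $\pi$ runs over the irreducible unitary modules and the Hecke operators act on the first factor. By Proposition~\ref{LOCAL} and Lemma~\ref{KOSZUL} all terms vanish unless $k\ge0$, $\beta=\emptyset$ and $i=i_k(\alpha)$. In that case only $\pi=L(k+\tau)$ contributes, and $H^i_\lambda(\pi)$ is one-dimensional. Thus
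\[ H^i(\oM,\cE_\lambda)\cong\Hom_{\fg,K}(L(k+\tau),\cA^2). \]
Since $|\tau|\le|\alpha|$, the pair $(k+\tau,0)$ is also stable. Moreover $i_k(\tau)=0$ and $\tau_k(\tau)=\tau$. The same formula therefore identifies the right hand side with $H^0(\oM,\cE_{k+\tau})=M_{k+\tau}(\Gamma)$.

Now let $\Gamma=\Sp_{2g}(\Z)$. A form of weight $k+\tau$ generates a representation of rank $2k<g$, so it is singular. By \cite{Fre80} it is a linear combination of theta series with harmonic coefficients of even unimodular lattices $L$ of rank $2k$. By \cite{KV} the coefficients of the right weight, which are $\GL_g$-equivariant pluriharmonic polynomials $h$ on $(L\otimes\C)^g$, form the representation $S_{[\tau]}(L\otimes\C)$. Averaging over $\Or(L)$ does not change the theta series. So $\bigoplus_LS_{[\tau]}(L\otimes\C)^{\Or(L)}$ surjects onto $M_{k+\tau}(\Gamma)$.

To see injectivity, let $y\in L^g$ be a basis of $L$ followed by zeros. Only $L$ contributes to the Fourier coefficient indexed by the Gram matrix of $y$, and it contributes $|\Or(L)|\,h(y)$. This determines $h$, because the $\GL_g(\C)$-orbit of $y$ is dense.
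\end{proof}

\begin{BEM}
The vanishing statement and the isomorphism with $M_{k+\tau}(\Gamma)$ also hold for every cocompact torsion-free lattice $\Gamma\subset G$. There $\cA=\cA^2$, and (\ref{su}) follows from Hodge theory.
\end{BEM}

\subsection{Comparison with the compact dual}

Call an equivariant bundle on $M^\vee$ a {\bf tensor bundle of size} $\le s$ if all its composition factors have weights $0+[\alpha;\beta]$ with $|\alpha|+|\beta|\le s$. Tensor products, duals and jet bundles of tensor bundles are again tensor bundles, of a size independent of $g$.

\begin{KOR}\label{EXT}
Let $\cE_1,\cE_2$ be tensor bundles of sizes $\le s_1$ and $\le s_2$. Then
\[ \Xi^*:\Ext^i_{[M^\vee/\Sp_{2g}]}(\cE_1,\cE_2)\longrightarrow\Ext^i_{\oM}(\Xi^*\cE_1,\Xi^*\cE_2) \]
is bijective for $g\ge4(s_1+s_2+i)+10$.
\end{KOR}

\begin{proof}
Let $Q\subset\Sp_{2g}(\C)$ be the parabolic with Lie algebra $\fq$, and identify equivariant bundles with $Q$-modules $V$. We must treat the map $H^i(Q,V)\to H^i(\oM,\Xi^*V)$ for $V=\cE_1^*\otimes\cE_2$.

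We have $H^\bullet(Q,V)=H^\bullet(\fq,K;V)$. By \ref{SU}, the inclusion of the constants $\C\subset\cA$ gives a second map to $H^\bullet(\oM,\Xi^*V)$. Both maps are morphisms of $\delta$-functors in $V$, and they agree in degree zero. Every class of positive degree in $H^\bullet(Q,V)$ vanishes in some larger finite dimensional module. Hence the two maps agree.

Let $V$ be irreducible of size $\le s_1+s_2$. By Propositions~\ref{DISC} and \ref{LOCAL} for $k=0$, only the trivial representation contributes to $H^j(\oM,\Xi^*V)$ for $j\le i+1$. It occurs in $\cA^2$ once, as the constants. So the map is bijective in these degrees. For general $V$, induction on the length and the five lemma give bijectivity for $j\le i$ and injectivity for $j=i+1$.
\end{proof}

\subsection{The open variety}

\begin{PAR}
By the higher Koecher principle \cite{Lan1}, the restriction map $H^i(\oM,\cE_\lambda)\to H^i(M,\cE_\lambda)$ is bijective for $i<g-1$. Therefore Theorem~\ref{MAIN} and Corollary~\ref{EXT} also hold with $M$ in place of $\oM$. We record two consequences, for neat $\Gamma$.
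\end{PAR}

\begin{KOR}
Let $Y\subset M$ be a complete intersection of $c$ scalar valued modular forms. If $k\ge0$ and $g\ge2k+4c+6$, then every regular section of $\omega^k$ on $Y$ is the restriction of a Siegel modular form of weight $k$.
\end{KOR}

\begin{proof}
Tensor the Koszul resolution of $\mathcal{O}_Y$ with $\omega^k$. The obstructions lie in groups $H^j(M,\omega^{l})$ with $1\le j\le c$ and $l\le k$. These vanish by Theorem~\ref{MAIN}.
\end{proof}

\begin{KOR}
Let $L$ be a positive definite even lattice of rank $2r$ and $\mathcal{X}\to M$ the universal abelian variety. Let $\mathcal{J}$ be the line bundle on $\mathcal{X}\otimes L$ whose sections are the Jacobi forms of weight $k$ and index $L$. Then $H^i(\mathcal{X}\otimes L,\mathcal{J})=0$ if $i>0$ and $g\ge2\max(k-r,0)+4i+6$.
\end{KOR}

\begin{proof}
The bundle $\mathcal{J}$ is ample on the fibres, so its higher direct images on $M$ vanish. By the theta decomposition, its direct image becomes a sum of copies of $\omega^{k-r}$ on a congruence cover. Pull-back to a finite \'etale cover is injective on cohomology, and Theorem~\ref{MAIN} applies on the cover.
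\end{proof}

\begin{thebibliography}{99}

\bibitem{BK} Y.~Benoist and T.~Kobayashi. Tempered reductive homogeneous spaces. \emph{J. Eur. Math. Soc.} 17 (2015), 3015--3036.

\bibitem{BMM} N.~Bergeron, J.~Millson and C.~Moeglin. The Hodge conjecture and arithmetic quotients of complex balls. \emph{Acta Math.} 216 (2016), 1--125.

\bibitem{Bor} A.~Borel. Stable real cohomology of arithmetic groups. \emph{Ann. Sci. \'Ecole Norm. Sup.} 7 (1974), 235--272. Part II in \emph{Manifolds and Lie groups}, Birkh\"auser, 1981.

\bibitem{CM} W.~Casselman and D.~Mili\v{c}i\'c. Asymptotic behavior of matrix coefficients of admissible representations. \emph{Duke Math. J.} 49 (1982), 869--930.

\bibitem{CO} W.~Casselman and M.~S. Osborne. The $\fn$-cohomology of representations with an infinitesimal character. \emph{Compositio Math.} 31 (1975), 219--227.

\bibitem{CHH} M.~Cowling, U.~Haagerup and R.~Howe. Almost $L^2$ matrix coefficients. \emph{J. Reine Angew. Math.} 387 (1988), 97--110.

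\bibitem{Enr} T.~J. Enright. Analogues of Kostant's $\mathfrak{u}$-cohomology formulas for unitary highest weight modules. \emph{J. Reine Angew. Math.} 392 (1988), 27--36.

\bibitem{FC} G.~Faltings and C.-L. Chai. \emph{Degeneration of abelian varieties}. Springer, 1990.

\bibitem{Fra} J.~Franke. Harmonic analysis in weighted $L_2$-spaces. \emph{Ann. Sci. \'Ecole Norm. Sup.} 31 (1998), 181--279.

\bibitem{Fre77} E.~Freitag. Stabile Modulformen. \emph{Math. Ann.} 230 (1977), 197--211.

\bibitem{Fre80} E.~Freitag. Thetareihen mit harmonischen Koeffizienten zur Siegelschen Modulgruppe. \emph{Math. Ann.} 254 (1980), 27--51.

\bibitem{HS} H.~Hecht and W.~Schmid. Characters, asymptotics and $\fn$-homology of Harish-Chandra modules. \emph{Acta Math.} 151 (1983), 49--151.

\bibitem{Hir} F.~Hirzebruch. Automorphe Formen und der Satz von Riemann-Roch. In \emph{Symposium internacional de topolog\'\i a algebraica}, Mexico City, 1958, 129--144.

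\bibitem{Hor} F.~H\"ormann. Generalized automorphic sheaves and the proportionality principle of Hirzebruch-Mumford. arXiv preprint, 2016.

\bibitem{How82} R.~Howe. On a notion of rank for unitary representations of the classical groups. In \emph{Harmonic analysis and group representations} (C.I.M.E., Cortona 1980), Liguori, 1982.

\bibitem{How89} R.~Howe. Transcending classical invariant theory. \emph{J. Amer. Math. Soc.} 2 (1989), 535--552.

\bibitem{KV} M.~Kashiwara and M.~Vergne. On the Segal-Shale-Weil representations and harmonic polynomials. \emph{Invent. Math.} 44 (1978), 1--47.

\bibitem{Kos} B.~Kostant. On the tensor product of a finite and an infinite dimensional representation. \emph{J. Funct. Anal.} 20 (1975), 257--285.

\bibitem{Lan1} K.-W. Lan. Higher Koecher's principle. \emph{Math. Res. Lett.} 23 (2016), 163--199.

\bibitem{Lan2} K.-W. Lan. Vanishing theorems for coherent automorphic cohomology. \emph{Res. Math. Sci.} 3 (2016), article 39.

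\bibitem{Li1} J.-S. Li. On the classification of irreducible low rank unitary representations of classical groups. \emph{Compositio Math.} 71 (1989), 29--48.

\bibitem{Li2} J.-S. Li. Singular unitary representations of classical groups. \emph{Invent. Math.} 97 (1989), 237--255.

\bibitem{LS} J.-S. Li and B.~Sun. Low degree cohomologies of congruence groups. arXiv:1901.00719.

\bibitem{Mum} D.~Mumford. Hirzebruch's proportionality theorem in the noncompact case. \emph{Invent. Math.} 42 (1977), 239--272.

\bibitem{Prz} T.~Przebinda. The duality correspondence of infinitesimal characters. \emph{Colloq. Math.} 70 (1996), 93--102.

\bibitem{SSW} S.~V. Sam, A.~Snowden and J.~Weyman. Homology of Littlewood complexes. \emph{Selecta Math.} 19 (2013), 655--698.

\bibitem{Su} J.~Su. Coherent cohomology of Shimura varieties and automorphic forms. arXiv:1810.12056.

\end{thebibliography}

\end{document}
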